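\documentclass[reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,mathrsfs,mathtools}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\XX}{\mathbb X}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sfd}{{\sf d}}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\Leb}{\mathscr L^1}
\newcommand{\Lip}{{\rm Lip}}
\newcommand{\lip}{{\rm lip}}
\newcommand{\Ent}{{\rm Ent}}
\newcommand{\CD}{{\sf CD}}
\newcommand{\RCD}{{\sf RCD}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title[Needle decompositions in infinite dimension]{Needle decompositions on infinite-dimensional\\ and extended metric-measure spaces}
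\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the localisation theorem under a lower Ricci bound, with no upper bound on the dimension. It holds on every Polish extended metric-topological probability space that satisfies $\CD(K,\infty)$ and in which quadratic optimal couplings between absolutely continuous measures are induced by maps. This class contains all $\RCD(K,\infty)$ probability spaces, all non-branching $\CD(K,\infty)$ probability spaces and all abstract Wiener spaces. Given a suitably integrable function $f$ with zero mean, we disintegrate the measure into Dirac masses and $K$-log-concave measures on geodesics, in such a way that $f$ has zero mean on each piece. As consequences we obtain:
\begin{itemize}
\item The sharp isoperimetric and $p$-Poincar\'e inequalities under curvature and diameter bounds.
\item The existence of solutions to the Monge problem for the distance cost.
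\item A dimension-free bound for a derivation of least mass with prescribed divergence.
\end{itemize}
The main step is valid on every $\CD(K,\infty)$ space. It shows, by an entropy argument, that the lengths in an optimal coupling for the distance cost can be made diffuse.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{General overview}
Extended metric-topological measure spaces were introduced by Ambrosio, Erbar and Savar\'e \cite{AES} in order to study lower Ricci bounds on infinite-dimensional objects, such as the Wiener space. Their first-order calculus is now well understood, thanks to Savar\'e \cite{Sav} and to the theory of Lipschitz derivations of Pasqualetto and Taipalus \cite{PT}. The latter authors point to Alberti representations, that is, decompositions of the measure along curves, as a possible next step.

Under a curvature bound, the most useful decomposition of this kind is the \emph{needle decomposition}, also called \emph{localisation}. Its curves are geodesics, they inherit the curvature bound, and they all respect one prescribed integral constraint. It reduces many sharp inequalities to problems on an interval. It is available in the following settings:
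\begin{itemize}
\item[\rm A)] Linear spaces and spheres, by the bisection method of Payne and Weinberger \cite{PW}, Gromov and V.~Milman \cite{GM}, and Lov\'asz and Simonovits \cite{LS}. Bobkov and Melbourne \cite{BM} extended this method to infinite-dimensional linear spaces.
\item[\rm B)] Weighted Riemannian manifolds, by Klartag \cite{Kla}, who replaced bisection with optimal transport for the distance cost. Ohta \cite{Oht} treated Finsler manifolds. Here the dimension parameter may be infinite, but the space is smooth and finite-dimensional.
\item[\rm C)] Essentially non-branching $\CD(K,N)$ spaces with $N<\infty$, by Cavalletti and Mondino \cite{CM1}, building on \cite{BC,Cav2}. See \cite{CM2,CMi} for some of the consequences.
\end{itemize}
To our knowledge, the nonsmooth case $N=\infty$ has remained open, already for $\RCD(K,\infty)$ spaces. We settle it here, both for metric and for extended spaces.

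\subsection{The localisation theorem}
The main result is Theorem \ref{thm:main}. Together with Lemma \ref{lem:potential}, it contains the following statement.
\medskip

\emph{Let $(X,\sfd,\mm)$ be an $\RCD(K,\infty)$ space with $\mm(X)=1$. Let $f\in L^1(\mm)$ satisfy $\int f\,\d\mm=0$ and $\int|f|\,\sfd(\cdot,x_0)\,\d\mm<\infty$ for some $x_0\in X$. Then there is a disintegration}
\[
\mm=\int\nu_x\,\d\mm(x),\qquad\int f\,\d\nu_x=0\quad\text{ for }\mm\text{-a.e.\ }x,
\]
\emph{in which each $\nu_x$ is either a Dirac mass, or a probability measure on a geodesic whose density $h$ with respect to arc length satisfies $(\log h)''\leq-K$.}
\medskip

We use neither the linearity of the heat flow nor any local compactness. Apart from $\CD(K,\infty)$, the only geometric assumption is that $W_2$-optimal couplings between two absolutely continuous measures are induced by maps. It takes the place of essential non-branching in C), and we do not know whether it can be removed. As in \cite{PT}, the reference measure is finite.

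\subsection{Couplings with diffuse lengths}
The needles are gradient lines of a Kantorovich potential $u$ for the transport of $f^+\mm$ to $f^-\mm$ with cost $\sfd$. The curvature condition, however, concerns the cost $\sfd^2$. When $N<\infty$, one links the two by moving a set along the gradient lines onto a level set of $u$. This transport is $W_2$-optimal. Its target is singular, but $\CD(K,N)$ still controls the intermediate measures. When $N=\infty$, the entropy inequality says nothing about a singular target. A priori, $f^+\mm$ and $f^-\mm$ could each meet every gradient line in a single point, with no part of the transport being $W_2$-optimal. On the Wiener space, Cavalletti \cite{Cav1} overcame this kind of degeneracy by finite-dimensional approximation, which is not available in general.

Theorem \ref{thm:diffuse} rules out the degeneracy on every $\CD(K,\infty)$ space. It gives an optimal coupling in which the length of the trip is diffuse even when one endpoint is known. After conditioning on the length, both marginals are still absolutely continuous, and the conditioned coupling is $W_2$-optimal.

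To find this coupling, we split each trip at a point $z$, attach travel times $s,t$ to the two legs, and minimise the joint entropy $S$ of $(z,s,t)$ among almost optimal trips. The curvature condition bounds $S$ by the entropies at the endpoints. Making the two legs independent given $z$ bounds those in terms of $S$. The result is $S\leq\frac45S+C$, where $C$ does not depend on the accuracy of the approximation.

Several ingredients have precedents. Writing the distance as a quadratic action with free travel time is classical, and was applied to the Monge problem in \cite{BB}. Selecting intermediate measures by minimising a functional is the method of Rajala \cite{Raj}. Recombining trips at a common point is used in \cite{Gig,RS}. Testing the curvature condition on $W_2$-optimal parts of a $W_1$-optimal coupling is the idea of \cite{Cav2,CM1}.

\subsection{Applications}
In Section \ref{s:appl} we prove the sharp isoperimetric and $p$-Poincar\'e inequalities under curvature and diameter bounds (Theorem \ref{thm:isop}). These are the $N=\infty$ counterparts of results in \cite{CM1,CM2}. For $\RCD(K,\infty)$ spaces with $K>0$ and no diameter bound, the isoperimetric inequality is due to Ambrosio and Mondino \cite{AM}, after Bakry and Ledoux \cite{BL}.

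We then solve the Monge problem for the distance cost (Theorem \ref{thm:monge}), which was known in finite dimension \cite{BC,Cav2} and on the Wiener space \cite{Cav1}. Finally, we construct a bounded derivation of least mass with prescribed divergence (Theorem \ref{thm:der}). This is a dimension-free analogue of the Evans--Gangbo bound on the transport density \cite{EG}.

\section{Preliminaries}
\subsection{Extended metric-topological measure spaces}
Let $\sfd\colon X\times X\to[0,+\infty]$ be an extended distance and $\tau$ a topology on $X$. We write $\Lip_b(X,\tau,\sfd)$ for the bounded $\tau$-continuous $\sfd$-Lipschitz functions, and $\Lip_{b,1}(X,\tau,\sfd)$ for those with Lipschitz constant at most $1$. Following \cite{AES}, we require that these functions generate $\tau$ and that
\[
\sfd(x,y)=\sup\big\{|\varphi(x)-\varphi(y)|\;\big|\;\varphi\in\Lip_{b,1}(X,\tau,\sfd)\big\}\quad\text{ for all }x,y\in X.
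\]
In particular, $\sfd$ is lower semicontinuous and $\sfd$-convergence implies $\tau$-convergence.

\emph{Throughout the paper, $\XX=(X,\tau,\sfd,\mm)$ is such a space, with $\tau$ Polish, $(X,\sfd)$ complete and $\mm$ a Borel probability measure.} Borel sets, compactness and weak convergence refer to $\tau$. We speak of the \textbf{metric case} when $\sfd$ is finite and induces $\tau$.

For finite measures $\mu_0,\mu_1$ of equal mass and $p=1,2$, let $W_p(\mu_0,\mu_1)^p\in[0,+\infty]$ be the least value of $\int\sfd^p\,\d\pi$ among their couplings $\pi$. It is attained. If $\pi$ is optimal with finite cost and $\pi'\leq C\pi$, then $\pi'$ is optimal between its own marginals. Two couplings with a common marginal can be glued along it. See \cite[Chapters 1 and 4]{Vil}.

\subsection{Entropy}
Let $\xi$ be a random variable with values in a Polish space that carries a reference probability measure. We denote by $\Ent(\xi)\in[0,+\infty]$ the relative entropy of its law, and we use the same symbol for the entropy of a measure. The reference measure on $X$ is $\mm$, and products carry the product of the reference measures. We write $\Ent(\xi\,|\,\eta)$ for the average entropy of the conditional law of $\xi$ given $\eta$. We use three standard facts (see e.g.\ \cite{DE}):
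\begin{itemize}
\item[\rm(E1)] $\Ent(\xi,\eta)=\Ent(\eta)+\Ent(\xi\,|\,\eta)$.
\item[\rm(E2)] $\Ent(\xi\,|\,\eta)\leq\Ent(\xi\,|\,\eta,\zeta)$, with equality if $\xi$ and $\zeta$ are independent given $\eta$.
\item[\rm(E3)] The entropy is weakly lower semicontinuous, jointly in the law and in the reference measure. For a fixed reference measure, its sublevel sets are tight.
\end{itemize}

\subsection{Curvature bounds and optimal maps}
Let $\mathcal P_c$ be the set of compactly supported probability measures on $X$ having bounded density with respect to $\mm$. If $w\coloneqq W_2(\mu_0,\mu_1)<\infty$ and $\lambda\in(0,1)$, we call $\mu$ a \textbf{$\lambda$-intermediate measure} when $W_2(\mu_0,\mu)=\lambda w$ and $W_2(\mu,\mu_1)=(1-\lambda)w$.

\begin{definition}[Curvature bound, optimal maps]
Let $K\in\R$.
\begin{itemize}
\item[\rm i)] $\XX$ satisfies $\CD(K,\infty)$ if, for all $\mu_0,\mu_1\in\mathcal P_c$ with $W_2(\mu_0,\mu_1)<\infty$ and all $\lambda\in(0,1)$, there is a $\lambda$-intermediate measure $\mu$ with
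\begin{equation}\label{eq:CD}
\Ent(\mu)\leq(1-\lambda)\Ent(\mu_0)+\lambda\,\Ent(\mu_1)-\frac K2\lambda(1-\lambda)W_2(\mu_0,\mu_1)^2.
\end{equation}
\item[\rm ii)] $\XX$ \textbf{has optimal maps} if every $W_2$-optimal coupling of finite cost between two measures in $\mathcal P_c$ is concentrated on the graph of a Borel map.
\end{itemize}
\end{definition}

In the metric case, i) follows from the condition of Lott, Sturm and Villani \cite{LV,Stu}.

\begin{example}\label{ex:spaces}
Both properties hold in the following cases.
\begin{itemize}
\item[\rm i)] $\RCD(K,\infty)$ probability spaces \cite{AGS} and, more generally, metric spaces on which the entropy is $K$-convex along every $W_2$-geodesic and $\CD(K,\infty)$ holds. The existence of optimal maps is the theorem of Rajala and Sturm \cite{RS}.
\item[\rm ii)] Non-branching metric $\CD(K,\infty)$ probability spaces, by Gigli \cite{Gig}.
\item[\rm iii)] Abstract Wiener spaces with the Cameron--Martin distance, with $K=1$. The curvature bound is proved in \cite{FSS} and the existence of optimal maps in \cite{FU}.
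\item[\rm iv)] The extended analogues of the spaces in i), by Proposition \ref{prop:maps}.
\end{itemize}
\end{example}

\subsection{Guiding functions and needles}
A \textbf{guiding function} is a Borel function $u\colon X\to\R$ with $|u(x)-u(y)|\leq\sfd(x,y)$ for all $x,y\in X$. It determines the Borel set
\[
\Gamma_u\coloneqq\big\{(x,y)\in X\times X\;\big|\;u(y)-u(x)=\sfd(x,y)\big\}.
\]
Two finite measures are \textbf{guided} by $u$ if they have a coupling concentrated on $\Gamma_u$.

We call a finite measure on $X\times X$ \textbf{tame} if its marginals have bounded densities and are concentrated on a compact set where $u$ is bounded. By inner regularity, if $\pi$ has absolutely continuous marginals, then there are increasing compact sets $C_k$, whose union has full $\mm$-measure, such that every $\pi|_{C_k\times C_k}$ is tame.

To produce guiding functions in the extended setting, we use the condition
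\begin{equation}\label{eq:V}
\sup\big\{{\rm Var}_\mm(\varphi)\;\big|\;\varphi\in\Lip_{b,1}(X,\tau,\sfd)\big\}<+\infty.
\end{equation}
It holds if $\sfd$ is bounded. It holds on Wiener spaces, by the Gaussian Poincar\'e inequality. In the metric case it holds whenever $\mm$ has finite second moment, and hence in Example \ref{ex:spaces} i), ii) when $K>0$ \cite{Stu}.

\begin{lemma}[Existence of guiding functions]\label{lem:potential}
Let $\mu_i=\rho_i\mm$, $i=0,1$, be finite measures of equal mass. Assume one of the following:
\begin{itemize}
\item[\rm a)] We are in the metric case and $\mu_0,\mu_1$ have finite first moment.
\item[\rm b)] Condition \eqref{eq:V} holds and $\rho_0,\rho_1\in L^2(\mm)$.
\end{itemize}
Then $\mu_0,\mu_1$ are guided by some $u\in L^1(\mu_0+\mu_1)$. Every coupling concentrated on $\Gamma_u$ is $W_1$-optimal, with cost $\int u\,\d(\mu_1-\mu_0)$.
\end{lemma}
\begin{proof}
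Case a) is the Kantorovich--Rubinstein theorem. In case b) we use its extended form \cite[Section 2.4]{Sav}:
\begin{equation}\label{eq:KR}
W_1(\mu_0,\mu_1)=\sup\bigg\{\int\varphi\,\d(\mu_1-\mu_0)\;\bigg|\;\varphi\in\Lip_{b,1}(X,\tau,\sfd)\bigg\}.
\end{equation}
By \eqref{eq:V}, the supremum is finite and has a maximising sequence $(\varphi_n)$ that is bounded in $L^2(\mm)$. By Mazur's lemma, we may assume that it converges in $L^2(\mm)$ and $\mm$-a.e. Set $u\coloneqq\limsup_n\varphi_n$ on the set $Y$ where this quantity is finite, and $u\coloneqq0$ elsewhere. Points of $Y$ are at infinite distance from $X\setminus Y$, so $u$ is a guiding function, and $u\in L^2(\mm)$. If $\pi$ is $W_1$-optimal, the non-negative functions $\sfd(x,y)-\varphi_n(y)+\varphi_n(x)$ tend to $0$ in $L^1(\pi)$. Hence $\pi$ is concentrated on $\Gamma_u$. The last claim follows by integrating $\sfd(x,y)=u(y)-u(x)$.
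\end{proof}

\begin{definition}[Needle]
A \textbf{$K$-needle} is a probability measure of the form $\gamma_\#(h\Leb|_I)$. Here $I\subseteq\R$ is a non-empty open interval, $\gamma\colon I\to(X,\sfd)$ is an isometric embedding, and $h\colon I\to(0,+\infty)$ is such that $\log h(t)+Kt^2/2$ is concave. The needle is \textbf{directed} by $u$ if $u(\gamma(t))-t$ is constant.
\end{definition}

\section{Optimal couplings with diffuse lengths}
The result of this section does not require optimal maps.

\begin{theorem}[Diffuse lengths]\label{thm:diffuse}
Let $\XX$ satisfy $\CD(K,\infty)$ and let $u$ be a guiding function. Let $\pi$ be a finite measure concentrated on $\Gamma_u\cap\{\sfd>0\}$, with marginals absolutely continuous with respect to $\mm$. Then there is a measure $\tilde\pi$, concentrated on the same set and with the same marginals, whose images under
\[
(x,y)\mapsto(x,\sfd(x,y))\quad\text{ and }\quad(x,y)\mapsto(y,\sfd(x,y))
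\]
are absolutely continuous with respect to $\mm\otimes\Leb$.
\end{theorem}
\begin{proof}
The conclusion is stable under countable sums. Splitting $\pi$ into countably many pieces and normalising, we may assume that $\pi$ is a tame probability measure and that $4L\leq\sfd\leq5L$ holds $\pi$-a.e., for some $L>0$. Let $\mu_0,\mu_1\leq B\mm$ be its marginals, and set
\[
W\coloneqq\int\sfd\,\d\pi=\int u\,\d(\mu_1-\mu_0)\leq5L.
\]
For $n\in\N$, let $\delta\coloneqq L/n$ and $G_n\coloneqq\delta\mathbb Z\cap(L,4L]$. The reference measure on $G_n$ is the uniform probability measure $\mathfrak g_n$ on its $3n$ points.
\smallskip

\textsc{Step 1: almost optimal trips.} We consider random variables $x,y,z\in X$ and $s,t\in G_n$, subject to
\begin{equation}\label{eq:marg}
x\sim\mu_0,\qquad y\sim\mu_1,\qquad{\rm law}(x,s)\leq3\,\mu_0\otimes\mathfrak g_n,\qquad{\rm law}(y,t)\leq3\,\mu_1\otimes\mathfrak g_n.
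\end{equation}
Let $\mathcal A_n$ be the set of laws of $(x,s,t,y)$ that satisfy \eqref{eq:marg} and
\begin{equation}\label{eq:cost1}
\E\bigg[\frac{\sfd(x,y)^2}{2(s+t)}+\frac{s+t}2\bigg]\leq W+\frac{\delta^2}L.
\end{equation}
Let $\mathcal C_n$ be the set of laws of $(x,s,z,t,y)$ that satisfy \eqref{eq:marg} and
\begin{equation}\label{eq:cost2}
\E\bigg[\frac{\sfd(x,z)^2}{2s}+\frac{\sfd(z,y)^2}{2t}+\frac{s+t}2\bigg]\leq W+\frac{\delta^2}L.
\end{equation}
Since $(a+b)^2/(s+t)\leq a^2/s+b^2/t$, forgetting $z$ maps $\mathcal C_n$ into $\mathcal A_n$. Note also that
\begin{equation}\label{eq:square}
\frac{\sfd(x,y)^2}{2(s+t)}+\frac{s+t}2=\sfd(x,y)+\frac{(s+t-\sfd(x,y))^2}{2(s+t)}.
\end{equation}

The set $\mathcal A_n$ is not empty. Take $(x,y)\sim\pi$, take $s$ independent of $(x,y)$ and uniform on $G_n\cap(L,2L]$, and put $t\coloneqq\delta\lceil\sfd(x,y)/\delta\rceil-s$. Given $(x,y)$, each of $s$ and $t$ is uniform on $n$ points of $G_n$, which gives \eqref{eq:marg}. Moreover $|s+t-\sfd(x,y)|\leq\delta$, so \eqref{eq:cost1} follows from \eqref{eq:square}.
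\smallskip

\textsc{Step 2: inserting an intermediate point.} We claim that, for every law in $\mathcal A_n$, there is a law in $\mathcal C_n$ under which $(x,s,t)$ and $(y,s,t)$ have the same distributions as before, and
\begin{equation}\label{eq:insert}
\Ent(z,s,t)\leq\frac45\big(\Ent(x,s,t)+\Ent(y,s,t)\big)+12|K|L^2.
\end{equation}
Fix a value of $(s,t)$ with positive probability. The conditional laws of $x$ and $y$ belong to $\mathcal P_c$, and their $W_2$-distance $w_{s,t}$ satisfies $w_{s,t}^2\leq\E[\sfd(x,y)^2\,|\,s,t]<\infty$. Apply $\CD(K,\infty)$ with $\lambda\coloneqq s/(s+t)\in[\frac15,\frac45]$, and glue optimal couplings between the intermediate measure and the two conditional laws. This defines a new conditional law of $(x,z,y)$, for which
\[
\E\bigg[\frac{\sfd(x,z)^2}{2s}+\frac{\sfd(z,y)^2}{2t}\;\bigg|\;s,t\bigg]=\frac{\lambda^2w_{s,t}^2}{2s}+\frac{(1-\lambda)^2w_{s,t}^2}{2t}=\frac{w_{s,t}^2}{2(s+t)}.
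\]
Keeping the law of $(s,t)$, we obtain an element of $\mathcal C_n$. Since $s+t\leq8L$, \eqref{eq:cost1} gives $\E[w_{s,t}^2]\leq16L\cdot6L$. Entropies are non-negative, so averaging \eqref{eq:CD} yields
\[
\Ent(z\,|\,s,t)\leq\frac45\big(\Ent(x\,|\,s,t)+\Ent(y\,|\,s,t)\big)+12|K|L^2.
\]
Adding $\Ent(s,t)\leq\frac85\Ent(s,t)$ and using (E1), we get \eqref{eq:insert}.
\smallskip

\textsc{Step 3: a minimiser with independent legs.} Define
\[
S_n\coloneqq\inf_{\mathcal C_n}\Ent(z,s,t).
\]
The right-hand side of \eqref{eq:insert} is finite, because $\mu_0,\mu_1\leq B\mm$ and $G_n$ is finite. Hence $S_n<\infty$. A minimising sequence is tight by (E3), and \eqref{eq:marg}, \eqref{eq:cost2} pass to weak limits because $\sfd$ is lower semicontinuous. So the infimum is attained.

Take a minimiser. Replace it with the law under which $(x,s,z)$ and $(z,t,y)$ keep their distributions, but $(x,s)$ and $(t,y)$ are independent given $z$. The new law is in $\mathcal C_n$, because each term in \eqref{eq:marg} and \eqref{eq:cost2} involves only one of the two triples. By (E1) and (E2), every law satisfies
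\[
\Ent(z,s,t)\geq\Ent(z)+\Ent(s\,|\,z)+\Ent(t\,|\,z).
\]
The replacement preserves the right-hand side and turns this inequality into an equality. The new law $P_n$ is therefore a minimiser too, and under $P_n$ we have
\begin{equation}\label{eq:split}
\Ent(s\,|\,z)+\Ent(t\,|\,z)\leq S_n.
\end{equation}

\textsc{Step 4: a uniform bound.} Under $P_n$, conditional independence gives
\[
\Ent(t\,|\,x,s)\leq\Ent(t\,|\,x,s,z)=\Ent(t\,|\,z).
\]
Also $\Ent(x,s)\leq\log(3B)$ by \eqref{eq:marg}. By (E1), and by symmetry, it follows that
\begin{equation}\label{eq:ends}
\Ent(x,s,t)\leq\log(3B)+\Ent(t\,|\,z),\qquad\Ent(y,s,t)\leq\log(3B)+\Ent(s\,|\,z).
\end{equation}
Now apply Step 2 to the law of $(x,s,t,y)$ under $P_n$. It produces a competitor for $S_n$. Thus \eqref{eq:insert}, \eqref{eq:ends} and \eqref{eq:split} give
\[
S_n\leq\frac45\big(2\log(3B)+S_n\big)+12|K|L^2.
\]
Since $S_n$ is finite, we conclude that $S_n\leq8\log(3B)+60|K|L^2$. By \eqref{eq:split} and \eqref{eq:ends}, the entropies $\Ent(x,s,t)$ and $\Ent(y,s,t)$ under $P_n$ are bounded independently of $n$.
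\smallskip

\textsc{Step 5: passage to the limit.} The laws of $(x,s,t,y)$ under $P_n$ are tight on $X\times[L,4L]^2\times X$. Consider a weak limit point. The measures $\mathfrak g_n$ converge to the normalised Lebesgue measure on $[L,4L]$. By (E3), the limit laws of $(x,s,t)$ and $(y,s,t)$ are absolutely continuous with respect to $\mm\otimes\mathscr L^2$. By lower semicontinuity, \eqref{eq:cost1} and \eqref{eq:square}, the limit satisfies
\[
\E\bigg[\sfd(x,y)+\frac{(s+t-\sfd(x,y))^2}{2(s+t)}\bigg]\leq W=\E[u(y)-u(x)].
\]
Since $u(y)-u(x)\leq\sfd(x,y)$, this forces $u(y)-u(x)=\sfd(x,y)=s+t>0$ almost surely. The law $\tilde\pi$ of $(x,y)$ has the required properties.
\end{proof}

\section{The needle decomposition}
In this section, $\XX$ satisfies $\CD(K,\infty)$ and has optimal maps, and $u$ is a fixed guiding function. We do not study all the gradient lines of $u$. We only use the motions along them that preserve absolute continuity.

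\subsection{Shifts along a guiding function}
For $t\in\R$, let
\[
\Gamma^t\coloneqq\big\{(x,y)\in X\times X\;\big|\;u(y)-u(x)=t,\ \sfd(x,y)=|t|\big\}.
\]
A \textbf{$t$-link} is a finite measure concentrated on $\Gamma^t$ with both marginals absolutely continuous with respect to $\mm$. Exchanging the two coordinates turns a $t$-link into a $(-t)$-link.

A tame $t$-link of mass one is $W_2$-optimal. Indeed, every coupling $\pi'$ of its marginals satisfies
\[
\int\sfd^2\,\d\pi'\geq\bigg(\int u(y)-u(x)\,\d\pi'(x,y)\bigg)^2=t^2.
\]

\begin{lemma}[Shifts]\label{lem:shift}
For every $t\in\R$ there are a Borel set $D_t\subseteq X$ and Borel maps $\Phi_t\colon D_t\to X$, $J_t\colon D_t\to(0,+\infty)$ such that:
\begin{itemize}
\item[\rm i)] $({\rm id},\Phi_t)_\#(\mm|_{D_t})$ is a $t$-link, and every $t$-link is concentrated on the graph of $\Phi_t$.
\item[\rm ii)] For $\mm$-a.e.\ $x\in D_t$ we have $\Phi_t(x)\in D_{-t}$ and $\Phi_{-t}(\Phi_t(x))=x$.
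\item[\rm iii)] $\int_{D_t}(F\circ\Phi_t)\,J_t\,\d\mm=\int_{D_{-t}}F\,\d\mm$ for every Borel function $F\geq0$.
\end{itemize}
\end{lemma}
\begin{proof}
A tame link is optimal, hence concentrated on a graph. Any link is an increasing limit of tame restrictions, so it is concentrated on a graph as well.

Countable sums of $t$-links are $t$-links, provided the total mass is finite. We can therefore choose a $t$-link $\pi_t$ for which the set $D_t$, where the density of the first marginal is positive, has maximal measure. Let $\Phi_t$ be the map that induces $\pi_t$. If $\pi$ is another $t$-link, then so is $\pi+\pi_t$. Its first marginal is concentrated on $D_t$ by maximality, and it is induced by a map, which must agree a.e.\ with $\Phi_t$. This proves i).

Exchanging the coordinates gives ii). Thus $\Phi_t$ and $\Phi_{-t}$ are essentially inverse to each other and preserve null sets. For iii), let $J_t$ be the density of $(\Phi_{-t})_\#(\mm|_{D_{-t}})$.
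\end{proof}

We take $D_0=X$, $\Phi_0={\rm id}$ and $J_0=1$. Since the shifts preserve null sets, statements that hold a.e.\ may be applied at the point $\Phi_t(x)$.

\begin{lemma}[Interpolation and composition]\label{lem:flow}
The following hold.
\begin{itemize}
\item[\rm i)] Let $t\neq0$ and $\lambda\in(0,1)$. For $\mm$-a.e.\ $x\in D_t$ we have $x\in D_{\lambda t}$, $(\Phi_{\lambda t}(x),\Phi_t(x))\in\Gamma^{(1-\lambda)t}$ and
\[
\log J_{\lambda t}(x)\geq\lambda\log J_t(x)+\frac K2\lambda(1-\lambda)t^2.
\]
\item[\rm ii)] Let $s,t\in\R$. For $\mm$-a.e.\ $x\in D_t$ we have $\Phi_t(x)\in D_s$ if and only if $x\in D_{s+t}$. In that case,
\[
\Phi_{s+t}(x)=\Phi_s(\Phi_t(x)),\qquad J_{s+t}(x)=J_s(\Phi_t(x))\,J_t(x).
\]
\item[\rm iii)] Let $a<b$, $\lambda\in(0,1)$ and $c\coloneqq(1-\lambda)a+\lambda b$. For $\mm$-a.e.\ $x\in D_a\cap D_b$ we have $x\in D_c$, $\sfd(\Phi_a(x),\Phi_b(x))=b-a$ and
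\[
\log J_c(x)\geq(1-\lambda)\log J_a(x)+\lambda\log J_b(x)+\frac K2\lambda(1-\lambda)(b-a)^2.
\]
\end{itemize}
\end{lemma}
\begin{proof}
{\bf i)} Replacing $u$ with $-u$ if necessary, assume $t>0$. Let $A\subseteq D_t$ have positive measure and be such that $({\rm id},\Phi_t)_\#(\mm|_A)$ is tame. Put $\mu_0\coloneqq\mm|_A/\mm(A)$ and $\mu_1\coloneqq(\Phi_t)_\#\mu_0$, so that $W_2(\mu_0,\mu_1)=t$. Let $\mu$ be a $\lambda$-intermediate measure satisfying \eqref{eq:CD}. It has finite entropy, so $\mu\ll\mm$. Gluing optimal couplings gives random variables $x\sim\mu_0$, $z\sim\mu$, $y\sim\mu_1$ with
\[
t=\E[u(z)-u(x)]+\E[u(y)-u(z)]\leq\E[\sfd(x,z)^2]^{1/2}+\E[\sfd(z,y)^2]^{1/2}=\lambda t+(1-\lambda)t.
\]
Equality forces $(x,z)\in\Gamma^{\lambda t}$ and $(z,y)\in\Gamma^{(1-\lambda)t}$ almost surely, and then also $(x,y)\in\Gamma^t$. The laws of $(x,z)$ and $(x,y)$ are links. Hence $x\in D_{\lambda t}$, $z=\Phi_{\lambda t}(x)$ and $y=\Phi_t(x)$ almost surely.

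By Lemma \ref{lem:shift}, for $r\in\{0,\lambda t,t\}$ the density of $(\Phi_r)_\#\mu_0$ at $\Phi_r(x)$ is $1/(\mm(A)J_r(x))$. The three entropies are finite, and \eqref{eq:CD} becomes
\[
\int_A\log J_{\lambda t}\,\d\mm\geq\lambda\int_A\log J_t\,\d\mm+\frac K2\lambda(1-\lambda)t^2\,\mm(A).
\]
This applies to every Borel subset of $A$ with positive measure, and countably many such sets $A$ cover almost all of $D_t$. The pointwise inequality follows.

{\bf ii)} Let $A\coloneqq\{x\in D_t:\Phi_t(x)\in D_s\}$. We claim that $(x,\Phi_s(\Phi_t(x)))\in\Gamma^{s+t}$ for a.e.\ $x\in A$. If $st\geq0$, this follows from the triangle inequality and the Lipschitz bound on $u$. If $st<0$, put $y\coloneqq\Phi_t(x)\in D_s\cap D_{-t}$. The numbers $s$ and $-t$ have the same sign. By i), or trivially when $s=-t$, the points $\Phi_{-t}(y)=x$ and $\Phi_s(y)$ are at distance $|s+t|$. This proves the claim.

It follows that $({\rm id},\Phi_s\circ\Phi_t)_\#(\mm|_A)$ is an $(s+t)$-link. Hence $x\in D_{s+t}$ and $\Phi_{s+t}(x)=\Phi_s(\Phi_t(x))$ for a.e.\ $x\in A$. The converse implication is the same statement at the point $\Phi_t(x)$, with steps $-t$ and $s+t$. The formula for $J_{s+t}$ follows by applying Lemma \ref{lem:shift} iii) twice.

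{\bf iii)} Apply i) at the point $\Phi_a(x)$ with $t=b-a$, and rewrite the result using ii).
\end{proof}

\subsection{The localisation theorem}
\begin{theorem}[Needle decomposition]\label{thm:main}
Let $\XX$ satisfy $\CD(K,\infty)$ and have optimal maps. Let $u$ be a guiding function. Then there is a Borel map $x\mapsto\nu_x$, from $X$ to the probability measures on $X$, with the following properties.
\begin{itemize}
\item[\rm i)] $\mm=\int\nu_x\,\d\mm(x)$. For $\mm$-a.e.\ $x$, we have $\nu_y=\nu_x$ for $\nu_x$-a.e.\ $y$.
\item[\rm ii)] Each $\nu_x$ is either $\delta_x$ or a $K$-needle directed by $u$.
\item[\rm iii)] Let $\rho_0\mm$ and $\rho_1\mm$ be finite measures guided by $u$, and put $f\coloneqq\rho_0-\rho_1$. Then for $\mm$-a.e.\ $x$ we have
\[
\int f\,\d\nu_x=0,\qquad\int_{\{u\leq c\}}f\,\d\nu_x\geq0\quad\text{ for every }c\in\R.
\]
In particular, $f=0$ holds $\mm$-a.e.\ on $\{x:\nu_x=\delta_x\}$.
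\end{itemize}
\end{theorem}
\begin{proof}
\textsc{Step 1: construction of the curves.} Let $X_0$ be a Borel set of full measure on which Lemma \ref{lem:flow} iii) holds for all rational $a<c<b$, and on which $(x,\Phi_q(x))\in\Gamma^q$ whenever $q\in\Q$ and $x\in D_q$. For $x\in X_0$, the set $\{q\in\Q:x\in D_q\}$ is an interval of $\Q$ containing $0$. Let $I_x\subseteq\R$ be the interior of its convex hull, and set
\[
T\coloneqq\{x\in X_0\;|\;I_x\neq\varnothing\}.
\]
Let $x\in T$. By completeness, $q\mapsto\Phi_q(x)$ extends from $I_x\cap\Q$ to an isometric embedding $\gamma_x\colon I_x\to X$, with $u(\gamma_x(t))=u(x)+t$. The function $\log J_q(x)+Kq^2/2$ is concave on $I_x\cap\Q$, hence locally Lipschitz. So $q\mapsto J_q(x)$ extends to a continuous function $h_x>0$ on $I_x$ such that $\log h_x(t)+Kt^2/2$ is concave. Both $\gamma_x(t)$ and $h_x(t)$ are Borel in $(x,t)$, being pointwise limits of Borel maps.
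\smallskip

\textsc{Step 2: real times.} Fix $t\neq0$ and apply Lemma \ref{lem:flow} iii) to all triples in $\Q\cup\{t\}$. For a.e.\ $x$ we obtain
\begin{equation}\label{eq:real}
\begin{split}
x\in T,\ t\in I_x\quad&\Longrightarrow\quad x\in D_t,\ \ \Phi_t(x)=\gamma_x(t),\ \ J_t(x)=h_x(t),\\
x\in D_t\quad&\Longrightarrow\quad x\in T,\ \ t\in\overline{I_x}.
\end{split}
\end{equation}
Let $N$ consist of $\Q$ and of those $t$ such that $t$ or $-t$ is an endpoint of $I_x$ for a set of points $x$ of positive measure. The set $N$ is countable. For $t\notin N$ we have $D_t=\{x\in T:t\in I_x\}$ up to a null set.

Fix $t\notin N$. Apply Lemma \ref{lem:flow} ii) for all $s\in\Q$, and \eqref{eq:real} at the times $s+t$. For a.e.\ $x\in D_t$, we find that $y\coloneqq\Phi_t(x)=\gamma_x(t)$ belongs to $T$ and satisfies
\begin{equation}\label{eq:cov}
I_y=I_x-t,\qquad\gamma_y(s)=\gamma_x(s+t),\qquad h_y(s)=\frac{h_x(s+t)}{h_x(t)}.
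\end{equation}
The last two identities hold first for rational $s\in I_y$, and then for all $s\in I_y$ by continuity. By Fubini's theorem, for a.e.\ $x\in T$ the identities \eqref{eq:cov} hold with $y=\gamma_x(t)$ for a.e.\ $t\in I_x$.
\smallskip

\textsc{Step 3: the disintegration.} For $x\in T$, put $M(x)\coloneqq\int_{I_x}h_x\,\d t>0$. By Step 2 and Lemma \ref{lem:shift} iii),
\[
\int_Te^{-|u|}M\,\d\mm=\int_\R\int_{D_t}e^{-|u|}J_t\,\d\mm\,\d t=\int_\R\int_{D_{-t}}e^{-|u-t|}\,\d\mm\,\d t\leq2.
\]
Hence $M<\infty$ a.e. We remove the null set $\{M=\infty\}$ from $T$ and define
\[
\nu_x\coloneqq\frac1{M(x)}(\gamma_x)_\#(h_x\Leb|_{I_x})\quad\text{ for }x\in T,\qquad\nu_x\coloneqq\delta_x\quad\text{ for }x\notin T.
\]
This map is Borel and satisfies ii). By \eqref{eq:cov}, for every $t\notin N$ we have
\begin{equation}\label{eq:inv}
\nu_{\Phi_t(x)}=\nu_x,\qquad M(\Phi_t(x))=\frac{M(x)}{J_t(x)}\quad\text{ for a.e.\ }x\in D_t.
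\end{equation}
The first identity and Fubini's theorem give the second claim in i). For every Borel function $F\geq0$, the second identity and Lemma \ref{lem:shift} iii) give
\[
\begin{split}
\int_T\int F\,\d\nu_x\,\d\mm(x)&=\int_\R\int_{D_t}(F\circ\Phi_t)\frac{J_t}M\,\d\mm\,\d t=\int_\R\int_{D_t}\frac FM\circ\Phi_t\,\d\mm\,\d t\\
&=\int_\R\int_{D_{-t}}\frac FM\,J_{-t}\,\d\mm\,\d t=\int_TF\,\d\mm.
\end{split}
\]
This completes the proof of i). As a consequence, for every bounded Borel function $G$ on the space of probability measures and every $g\in L^1(\mm)$, we have
\begin{equation}\label{eq:cond}
\int G(\nu_x)\,g(x)\,\d\mm(x)=\int G(\nu_x)\bigg(\int g\,\d\nu_x\bigg)\d\mm(x).
\end{equation}

\textsc{Step 4: the needles are balanced.} Take a coupling of $\rho_0\mm$ and $\rho_1\mm$ concentrated on $\Gamma_u$. Keep its diagonal part, and replace the remainder with the measure $\tilde\pi$ given by Theorem \ref{thm:diffuse}. Call the resulting coupling $\pi$.

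Disintegrate $\tilde\pi$ with respect to the length $\ell=\sfd(x,y)$. The law of $\ell$ is absolutely continuous, so it does not charge $N$. For almost every $\ell$, both marginals of the conditional measure are absolutely continuous with respect to $\mm$, so this measure is an $\ell$-link. By Lemma \ref{lem:shift} i) and \eqref{eq:inv}, it is concentrated on pairs with $\nu_y=\nu_x$. Therefore
\[
\nu_y=\nu_x\quad\text{ and }\quad u(x)\leq u(y)\qquad\text{ for }\pi\text{-a.e.\ }(x,y).
\]
For every bounded Borel function $G\geq0$ and every $c\in\R\cup\{+\infty\}$, it follows that
\[
\int_{\{u\leq c\}}G(\nu_x)f(x)\,\d\mm(x)=\int G(\nu_x)\big(\mathbf 1_{\{u(x)\leq c\}}-\mathbf 1_{\{u(y)\leq c\}}\big)\,\d\pi(x,y)\geq0,
\]
with equality when $c=+\infty$. By \eqref{eq:cond} and the arbitrariness of $G$, for a.e.\ $x$ we get $\int f\,\d\nu_x=0$ and $\int_{\{u\leq c\}}f\,\d\nu_x\geq0$ for all rational $c$. Right-continuity in $c$ gives iii).
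\end{proof}

By i) and \eqref{eq:cov}, for a.e.\ $x\in T$ we have $0\in I_x$, and then $\gamma_x(0)=x$ and $h_x(0)=1$. So almost every point lies on its own needle. Up to a null set, the fibres of $x\mapsto\nu_x$ partition $X$ into single points and subsets of geodesics.

\section{Applications}\label{s:appl}
In this section, $\XX$ satisfies $\CD(K,\infty)$ and has optimal maps. We keep the notation $T,I_x,\gamma_x,h_x,M$ from the last proof. For $\varphi\in\Lip_b(X,\tau,\sfd)$, the asymptotic slope $\lip_\sfd(\varphi)(x)$ is the infimum of the Lipschitz constants of $\varphi$ on the $\tau$-neighbourhoods of $x$. Along any isometric curve $\gamma$ we have $|(\varphi\circ\gamma)'|\leq\lip_\sfd(\varphi)\circ\gamma$ almost everywhere.

\subsection{Sharp isoperimetric and Poincar\'e inequalities}
For a Borel set $A\subseteq X$, let $A^r$ be the set of points at distance less than $r$ from $A$. It is analytic, hence universally measurable. The Minkowski content of $A$ is
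\[
\mm^+(A)\coloneqq\liminf_{r\searrow0}\frac{\mm(A^r\setminus A)}r.
\]
For $D\in(0,+\infty]$, let $\mathcal N_{K,D}$ be the set of $K$-needles in $\R$ whose interval has length at most $D$. For $v\in(0,1)$ and $p\in(1,\infty)$, define
\[
\begin{split}
\mathcal I_{K,D}(v)&\coloneqq\inf\big\{\nu^+(A)\;\big|\;\nu\in\mathcal N_{K,D},\ \nu(A)=v\big\},\\
\Lambda_{p,K,D}&\coloneqq\inf\bigg\{\frac{\int|\psi'|^p\,\d\nu}{\int|\psi|^p\,\d\nu}\;\bigg|\;\nu\in\mathcal N_{K,D},\ \int|\psi|^{p-2}\psi\,\d\nu=0\bigg\}.
\end{split}
\]
Here $A$ ranges over the Borel subsets of the interval of $\nu$, and $\psi$ over the non-zero bounded Lipschitz functions on it. For explicit formulas for the model profiles, see E.~Milman \cite{Mil}. For example, if $K>0$ then $\mathcal I_{K,\infty}$ is $\sqrt K$ times the Gaussian isoperimetric profile \cite{BL}, and $\Lambda_{2,0,D}=\pi^2/D^2$ \cite{PW}.

We write $W^{1,p}(\XX)$ for the Sobolev space of \cite{PT} and $|Dg|$ for the minimal weak gradient. By \cite[Section 5.2]{PT}, every $g\in W^{1,p}(\XX)$ is an $L^p(\mm)$-limit of functions $g_n\in\Lip_b(X,\tau,\sfd)$ with $\lip_\sfd(g_n)\to|Dg|$ in $L^p(\mm)$.

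\begin{theorem}[Sharp inequalities]\label{thm:isop}
Assume \eqref{eq:V}, and let $D\in(0,+\infty]$ satisfy $\sfd\leq D$. Then
\[
\mm^+(A)\geq\mathcal I_{K,D}(\mm(A)),\qquad\Lambda_{p,K,D}\,\min_{c\in\R}\int|g-c|^p\,\d\mm\leq\int|Dg|^p\,\d\mm
\]
for every Borel set $A$ with $0<\mm(A)<1$, every $p\in(1,\infty)$ and every $g\in W^{1,p}(\XX)$.
\end{theorem}
\begin{proof}
Apply Lemma \ref{lem:potential} and Theorem \ref{thm:main} to $f^+\mm$ and $f^-\mm$, where $f\coloneqq\mathbf 1_A-\mm(A)$. Since $f$ never vanishes, almost every $\nu_x$ is a $K$-needle, of length at most $D$, with $\nu_x(A)=\mm(A)$. The set $\gamma_x^{-1}(A^r)$ contains the $r$-neighbourhood of $\gamma_x^{-1}(A)$ in $I_x$. Hence $\nu_x^+(A)\geq\mathcal I_{K,D}(\mm(A))$, and the first inequality follows from Fatou's lemma.

For the second inequality, let $g\in\Lip_b(X,\tau,\sfd)$, and choose $c$ so that $f\coloneqq|g-c|^{p-2}(g-c)$ has zero mean. Consider the decomposition associated with $f$. For a.e.\ $x$ we have
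\[
\Lambda_{p,K,D}\int|g-c|^p\,\d\nu_x\leq\int\lip_\sfd(g)^p\,\d\nu_x.
\]
On needles this follows from the definition of $\Lambda_{p,K,D}$, and on Dirac masses the left-hand side vanishes. Integrate in $x$, and then approximate a general $g\in W^{1,p}(\XX)$.
\end{proof}

If $K>0$ or $D<\infty$, every element of $\mathcal N_{K,D}$ turns the closure of its interval into an $\RCD(K,\infty)$ space satisfying the hypotheses. So neither inequality can be improved.

\subsection{The Monge problem}
\begin{theorem}[Optimal maps for the distance cost]\label{thm:monge}
Let $\mu_0=\rho_0\mm$ and $\mu_1=\rho_1\mm$ be as in Lemma \ref{lem:potential}. Then there is a Borel map $\Psi\colon X\to X$ such that
\[
\Psi_\#\mu_0=\mu_1,\qquad\int\sfd(x,\Psi(x))\,\d\mu_0(x)=W_1(\mu_0,\mu_1).
\]
\end{theorem}
\begin{proof}
Let $u$ be given by Lemma \ref{lem:potential}. Outside $T$ we have $\rho_0=\rho_1$ a.e., and we set $\Psi(x)\coloneqq x$. For a.e.\ $x\in T$, consider the continuous distribution functions
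\[
F_i^x(t)\coloneqq\int_{I_x\cap(-\infty,t]}(\rho_i\circ\gamma_x)\,h_x\,\d\Leb,\qquad i=0,1.
\]
By Theorem \ref{thm:main} iii), they have the same total mass and $F_0^x\geq F_1^x$. Hence the monotone rearrangement of $\rho_0\nu_x$ onto $\rho_1\nu_x$ exists, and it moves almost every point forward along $\gamma_x$. By \eqref{eq:cov}, all these rearrangements are given $\mu_0$-a.e.\ by the single Borel formula
\[
\Psi(x)\coloneqq\gamma_x\big(\inf\{t\in I_x\;|\;F_1^x(t)\geq F_0^x(0)\}\big).
\]
Theorem \ref{thm:main} i) gives $\Psi_\#\mu_0=\mu_1$. Since $(x,\Psi(x))\in\Gamma_u$ for $\mu_0$-a.e.\ $x$, the map is optimal by Lemma \ref{lem:potential}.
\end{proof}

\subsection{Derivations of least mass}
We recall the terminology of \cite[Section 4]{PT}. A \textbf{Di Marino derivation} is a linear map $b\colon\Lip_b(X,\tau,\sfd)\to L^0(\mm)$ that obeys the Leibniz rule and satisfies $|b(\varphi)|\leq G\,\lip_\sfd(\varphi)$ for some function $G$ and all $\varphi$. The least such $G$ is denoted by $|b|$. We say that $b$ has divergence $f$ if $\int b(\varphi)\,\d\mm=-\int\varphi f\,\d\mm$ for all $\varphi$. In that case, \eqref{eq:KR} shows that $\int|b|\,\d\mm\geq W_1(f^+\mm,f^-\mm)$.

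\begin{theorem}[Bounded derivations of least mass]\label{thm:der}
Assume $K>0$ and \eqref{eq:V}. Let $f\in L^\infty(\mm)$ have zero mean. Then there is a Di Marino derivation $b$ with divergence $f$ such that
\[
\int|b|\,\d\mm=W_1(f^+\mm,f^-\mm),\qquad\||b|\|_{L^\infty(\mm)}\leq\sqrt{\frac\pi{2K}}\,\|f\|_{L^\infty(\mm)}.
\]
\end{theorem}
\begin{proof}
Let $u$ guide $f^+\mm$ and $f^-\mm$, as in Lemma \ref{lem:potential}. For $x\in T$, put
\[
F_x(t)\coloneqq\int_{I_x\cap(-\infty,t]}(f\circ\gamma_x)\,h_x\,\d\Leb.
\]
By Theorem \ref{thm:main} iii), for a.e.\ $x\in T$ the function $F_x$ is non-negative and tends to $0$ at both ends of $I_x$. Define
\[
\sigma(x)\coloneqq F_x(0),\qquad b(\varphi)(x)\coloneqq\sigma(x)\,(\varphi\circ\gamma_x)'(0)
\]
on $T$, and set both equal to $0$ elsewhere. The derivative exists for a.e.\ $x\in T$, by \eqref{eq:cov} and Theorem \ref{thm:main} i). Thus $b$ is a Di Marino derivation with $|b|\leq\sigma$. Again by \eqref{eq:cov}, for a.e.\ $x\in T$ we have
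\[
\sigma\circ\gamma_x=\frac{F_x}{h_x},\qquad b(\varphi)\circ\gamma_x=\frac{F_x}{h_x}\,(\varphi\circ\gamma_x)'\quad\text{ a.e.\ on }I_x.
\]
Let $H_x$ be the distribution function of $h_x/M(x)$. The one-dimensional Gaussian isoperimetric inequality \cite{BL} and the concavity of the Gaussian profile give
\[
h_x\geq\sqrt{2K/\pi}\,M(x)\min\{H_x,1-H_x\}.
\]
On the other hand, $F_x\leq\|f\|_{L^\infty(\mm)}M(x)\min\{H_x,1-H_x\}$. This proves the bound on $\sigma$.

Since $K>0$, the function $h_x$ has Gaussian decay. Integrating by parts on $I_x$, we get
\[
\int b(\varphi)\,\d\nu_x=-\int\varphi f\,\d\nu_x,\qquad\int\sigma\,\d\nu_x=-\int uf\,\d\nu_x.
\]
Both identities also hold for a.e.\ $x\notin T$, because $f=0$ a.e.\ there. Integrating in $x$, we find that $b$ has divergence $f$ and that $\int|b|\,\d\mm\leq-\int uf\,\d\mm=W_1(f^+\mm,f^-\mm)$. The reverse inequality was noted above.
\end{proof}

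\appendix
\section{Optimal maps in the extended setting}
In the metric case, the next result is the theorem of Rajala and Sturm \cite{RS}. We give a short proof that also covers extended distances. As in \cite{Gig,RS}, the contradiction comes from a loss of $\log2$ in the entropy.

\begin{proposition}\label{prop:maps}
Suppose that, for all $\lambda\in(0,1)$ and all probability measures $\mu_0,\mu_1$ with finite entropy and $W_2(\mu_0,\mu_1)<\infty$, $\lambda$-intermediate measures exist and all of them satisfy \eqref{eq:CD}. Then $\XX$ has optimal maps.
\end{proposition}
\begin{proof}
Suppose that an optimal coupling $\pi$ of finite cost between measures in $\mathcal P_c$ is not induced by a map. Let $\pi_x$ be its conditional measures given the first coordinate. There are a Borel set $B$ and $\varepsilon>0$ such that $A\coloneqq\{x:\varepsilon\leq\pi_x(B)\leq1-\varepsilon\}$ has positive mass. Condition $x$ on $A$, and then condition $\pi_x$ on $B$ or on $X\setminus B$. This gives couplings $\pi^0,\pi^1\leq C\pi$ with equal first marginals and mutually singular second marginals. Both are optimal, and so is their average. Let $w^2$ be the cost of the average.

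Let $n\geq2$ be a power of $2$. By repeated bisection and gluing, we construct a uniform label $i\in\{0,1\}$ and random points $\xi_0,\dots,\xi_n$ as follows. Given $i$, the laws of $\xi_0,\xi_n$ are the marginals of $\pi^i$, and
\[
\E[\sfd(\xi_{k-1},\xi_k)^2\,|\,i]=n^{-2}\int\sfd^2\,\d\pi^i\quad\text{ for }k=1,\dots,n.
\]
Since $\E[\sfd(\xi_0,\xi_n)^2]\geq w^2$, equality holds in the triangle and Cauchy--Schwarz inequalities. So the law of $(\xi_0,\xi_n)$ is optimal, and $\sfd(\xi_k,\xi_l)=\frac{|k-l|}n\sfd(\xi_0,\xi_n)$ almost surely. Both properties survive conditioning on an event of positive probability. The hypothesis then shows that, for every finitely-valued random variable $\eta$, all the entropies $\Ent(\xi_k\,|\,\eta)$ are finite and
\begin{equation}\label{eq:second}
\Ent(\xi_{k-1}\,|\,\eta)-2\,\Ent(\xi_k\,|\,\eta)+\Ent(\xi_{k+1}\,|\,\eta)\geq Kw^2/n^2\quad\text{ for }0<k<n.
\end{equation}

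Write $e_k\coloneqq\Ent(\xi_k)$, and let ${\sf H}$ denote Shannon entropy. Then $\Ent(\xi_k\,|\,\eta)=e_k+{\sf H}(\eta)-{\sf H}(\eta\,|\,\xi_k)$. If $\eta$ is a function of $\xi_k$, \eqref{eq:second} therefore gives
\[
{\sf H}(\eta\,|\,\xi_{k-1})\leq a_k\coloneqq e_{k-1}-2e_k+e_{k+1}+|K|w^2/n^2.
\]
We have ${\sf H}(i\,|\,\xi_{k-1})\leq{\sf H}(i\,|\,\eta)+{\sf H}(\eta\,|\,\xi_{k-1})$. Letting $\eta$ run through a refining sequence of finite partitions that generates $\sigma(\xi_k)$, we get ${\sf H}(i\,|\,\xi_{k-1})\leq{\sf H}(i\,|\,\xi_k)+a_k$. Sum over $0<k<n$, and use ${\sf H}(i\,|\,\xi_0)=\log2$ and ${\sf H}(i\,|\,\xi_n)=0$. The result is
\[
\log2\leq(e_0-e_1)+\big(\Ent(\xi_n\,|\,i)-\Ent(\xi_{n-1}\,|\,i)\big)+|K|w^2/n.
\]
The laws of $\xi_0$ and $\xi_n$ given $i$ do not depend on $n$. As $n\to\infty$, the laws of $\xi_1$ and $\xi_{n-1}$ given $i$ converge to them in $W_2$. They also converge weakly, because $\Lip_b(X,\tau,\sfd)$ is a lattice that generates $\tau$. By (E3), the right-hand side has non-positive upper limit, which is a contradiction.
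\end{proof}

\end{document}
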